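\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\VT}{\mathrm{VT}}
\newcommand{\DD}{\mathcal{D}}

\title{The Hamming Bound for Deletion Codes, and the (near) Optimality of Varshamov--Tenengolts Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Hamming bound is the most basic limit on codes that correct substitutions. Its proof does not carry over to deletions, because the number of subsequences of a word depends heavily on the word.

We show that the bound holds nonetheless. For all $q\ge2$ and $t<n$, a $q$-ary code of length $n$ that is list-decodable from $t$ deletions with lists of size $L$ has at most $Lq^n/\big(\binom{n-1}{t}(q-1)^t\big)$ codewords. Consequently, the capacity of list-decoding from a $\delta$ fraction of deletions is exactly $1-h_q(\delta)$, over every alphabet and for every $\delta\le 1-1/q$.

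For a single binary deletion we go much further. Varshamov--Tenengolts codes are conjectured to be the largest codes of their length, and this was known up to a factor of $1+O(n^{-2})$. We prove it up to an exponentially small error: the largest code has between $2^n/(n+1)$ and $2^n/(n+1)+1.675^n$ codewords.
\end{abstract}

\section{Introduction}

Two questions are asked about every model of noise: how high a rate can a code have, and can that rate be attained by an explicit and efficient code? For the Binary Deletion Channel ($\text{BDC}_p$), which deletes each bit independently with probability $p$, the second question is well understood. In particular, Rubinstein \cite{Rub21} showed that any family of codes for this channel can be made efficient at an arbitrarily small cost in rate. The first question is open, and the capacity of the channel is known only approximately \cite{Pap26}.

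In this paper we study the first question when the deletions are chosen by an adversary.

For substitutions, the starting point is a volume argument. Every word of length $n$ over an alphabet of size $q$ is within Hamming distance $t$ of exactly
\[
V_q(n,t)=\sum_{i=0}^t\binom ni(q-1)^i
\]
words, so a code that corrects $t$ substitutions has at most $q^n/V_q(n,t)$ codewords. This is the Hamming bound. It shows that Hamming codes are optimal, and it gives the capacity $1-h_q(\delta)$ of list-decoding from a $\delta$ fraction of substitutions. Here $h_q(\delta)=\delta\log_q(q-1)-\delta\log_q\delta-(1-\delta)\log_q(1-\delta)$.

Deletions do not have this regularity. For instance, a single deletion turns $010101$ into one of six words, while it can turn $000000$ only into $00000$. When $t$ is linear in $n$, the sizes of these balls differ by exponential factors. A code might therefore hope to beat the volume argument by preferring words with long runs. For random deletions this preference does pay off: the $\text{BDC}_p$ has positive capacity for every $p<1$. We will show that against an adversary it gains essentially nothing.

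\subsection{Previous Work}

We mention only the work closest to ours, and refer to the surveys \cite{Slo02,HS21} for background.

Levenshtein \cite{Lev66} showed that for fixed $t$, a binary code correcting $t$ deletions has at most $(1+o(1))\,t!\,2^n/n^t$ codewords. Non-asymptotic bounds were given by Levenshtein \cite{Lev02}, by Kulkarni and Kiyavash \cite{KK13} and by Cullina and Kiyavash \cite{CK16}. When $t=\delta n$, these bounds exceed $q^n/V_q(n,t)$ by exponential factors. So does Yasunaga's Elias-type bound of $(1-h_q(\delta))/(1-\delta)$ on the rate \cite{Yas24}.

For list-decoding, uniformly random codes achieve the rate $1-h_q(\delta)$. Upper bounds were given by Haeupler, Shahrasbi and Sudan \cite{HSS18}, and the error fractions that allow a positive rate were found by Guruswami, Haeupler and Shahrasbi \cite{GHS20}. Recently, Con, Doron and Ribeiro \cite{CDR26} determined the capacity of list-decoding binary codes from \emph{insertions}. For deletions they bounded it from above by the capacity of the $\text{BDC}_\delta$, leaving its value open.

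For a single binary deletion, Levenshtein \cite{Lev66} showed that the Varshamov--Tenengolts codes \cite{VT65}
\[
\VT_a(n)=\Big\{x\in\{0,1\}^n:\ \sum_i i\,x_i\equiv a \pmod{n+1}\Big\}
\]
correct the deletion and are asymptotically optimal. The largest of them is $\VT_0(n)$, which has at least $2^n/(n+1)$ codewords. It is a long-standing conjecture that no code is larger \cite{Slo02}, and this has been verified for $n\le 11$ \cite{NHAN23}. For general $n$, the ratio between the optimum and $|\VT_0(n)|$ was bounded by $1+O(1/n)$ in \cite{KK13}. This was refined in \cite{FVY15,CK16}, and the best bound we know of is $1+O(1/n^2)$ \cite{CK16}.

\subsection{Main Contribution}

Let $M_q(n,t,L)$ be the size of the largest $q$-ary code of length $n$ in which every word of length $n-t$ is a subsequence of at most $L$ codewords. The case $L=1$ is that of codes correcting $t$ deletions.

\begin{theorem}[Hamming Bound for Deletions]\label{thm:hamming}
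For all $q\ge2$, $L\ge1$ and $0\le t<n$,
\[
M_q(n,t,L)\le \frac{L\,q^n}{\binom{n-1}{t}(q-1)^t}.
\]
In particular, if $\delta=t/n<1-1/q$, then
\[
M_q(n,t,L)\le \frac{1}{1-\frac{q}{q-1}\delta}\cdot\frac{L\,q^n}{V_q(n,t)}.
\]
\end{theorem}

When $\delta$ is bounded away from $1-1/q$ and $n\log_2q\le L\le V_q(n,t)$, random codes match this bound up to a constant factor (Proposition \ref{prop:random}). This answers the question left open in \cite{CDR26}, for every alphabet.

\begin{corollary}[List-Decoding Capacity]\label{cor:capacity}
The capacity of list-decoding $q$-ary codes from a $\delta$ fraction of deletions is $1-h_q(\delta)$ for $\delta\le1-1/q$, and $0$ for larger $\delta$.
\end{corollary}

For $q=2$ this is Gallager's classical lower bound on the capacity of the $\text{BDC}_\delta$ \cite{Gal61}. His rate is therefore exactly the threshold for worst-case guarantees. A code of any higher rate, however well it performs on the random channel, has a possible received word that is consistent with exponentially many codewords.

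For $t=1$ the bound of Theorem \ref{thm:hamming} is off by a factor of $1+O(1/n)$. Our second result removes this loss.

\begin{theorem}[Near Optimality of VT Codes]\label{thm:vt}
For all $n\ge1$ and $1\le L\le n+1$,
\[
\frac{L\,2^n}{n+1}\le M_2(n,1,L)\le\frac{L\,2^n}{n+1}+1.675^n .
\]
In particular, no binary single-deletion-correcting code has more than $|\VT_0(n)|+2^{3n/4}$ codewords.
\end{theorem}

It should be stressed that we do not prove the exact optimality of $\VT_0(n)$. In fact, we show that no sphere-packing argument of the kind used here can prove it (Proposition \ref{prop:limit}).

\subsection{An Overview of Kulkarni and Kiyavash's Bound}

Our proofs use the framework of \cite{KK13}, so we begin by recalling it. Give each received word $y$ a weight $v(y)\ge0$, in such a way that the subsequences of every transmitted word have total weight at least $1$. Distinct codewords have disjoint sets of subsequences, so the size of a code is at most $\sum_yv(y)$.

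For one deletion, Kulkarni and Kiyavash take $v(y)=1/r(y)$, where $r(y)$ is the number of runs of $y$. This works because a word $x$ has $r(x)$ subsequences of length $n-1$, and none of them has more runs than $x$. For $t$ deletions they use the reciprocal of the number of subsequences of $y$. The loss in both cases comes from words whose subsequences have total weight greater than $1$, and for $t=\delta n$ this excess is exponential.

\subsection{Sketch of the Proof}

Both theorems come from new weights.

For Theorem \ref{thm:hamming} we take
\[
v(y)=\binom{t+r(y)-1}{t}^{-1}.
\]
The denominator is Levenshtein's \emph{upper} bound on the number of subsequences of a word with $r(y)$ runs, so these weights look much too small. They suffice because a word with unusually few subsequences also loses many runs when letters are deleted from it.

To see where they come from, consider an adversary who reads $x$ from left to right. A letter equal to the last surviving letter is always kept, and any other letter is deleted with probability $z$. This adversary outputs each subsequence $y$ with probability $z^{|x|-|y|}(1-z)^{r(y)}$, which depends on $x$ only through its length. (A two-state Markov distribution also underlies the result of \cite{CDR26} on insertions.) Our weights are averages of these probabilities over $z$. The main work is to pass from a random number of deletions to exactly $t$, without any loss. We do this by showing that a certain polynomial has non-negative coefficients, which in turn follows from an explicit injection between subsequences.

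For Theorem \ref{thm:vt} we need weights whose sums are almost exactly $1$. Let $U$ be the operator that sums a function over the words obtained by one deletion. We would like to solve $Uv=1$, which has no solution in general. However,
\[
v=\int_0^\theta e^{-sU}1\,ds\qquad\text{satisfies}\qquad Uv=1-e^{-\theta U}1 .
\]
The function $e^{-sU}1$ is an alternating sum with huge cancellations. We show that it nevertheless stays positive for $s$ up to a constant $\theta$ that does not depend on $n$. Its average can be computed exactly and is exponentially small, so positivity is all that is needed to control the error.

The operator $U$ is well known in algebraic combinatorics. It appears in Fomin's dual graded graphs \cite{Fom94}, and it is the Pieri rule for quasisymmetric functions. Our formula for $e^{-sU}1$ was suggested by the harmonic functions of Gnedin and Olshanski \cite{GO06}, taken with a \emph{negative} continuous part. The proofs below use none of this theory.

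\subsection{Organization}

Section \ref{sec:prelim} sets up the notation. In Section \ref{sec:weights} we prove the inequality behind our weights, and in Section \ref{sec:capacity} we deduce Theorem \ref{thm:hamming} and Corollary \ref{cor:capacity}. Section \ref{sec:single} constructs the sharper weights for a single deletion, and Section \ref{sec:analysis} shows that they are positive and proves Theorem \ref{thm:vt}. Section \ref{sec:discussion} discusses limitations and open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Subsequences and Runs}

Let $\Sigma$ be an alphabet of size $q$, and let $\varnothing$ be the empty word. We write $y\preceq x$ if $y$ is a subsequence of $x$. A \emph{run} is a maximal block of equal letters, and $r(y)$ is the number of runs of $y$, with $r(\varnothing)=0$. For $k\ge1$, exactly $q(q-1)^j\binom{k-1}{j}$ words of length $k$ have $j+1$ runs.

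Let $D_t(x)$ be the set of \emph{distinct} subsequences of $x$ of length $|x|-t$. We use one classical fact.

\begin{theorem}[Levenshtein \cite{Lev74}]\label{thm:super}
Every $y\in\Sigma^{n-t}$ is a subsequence of exactly $V_q(n,t)$ words of length $n$.
\end{theorem}

\subsection{List-Decodable Codes}

\begin{definition}
A code $C\subseteq\Sigma^n$ is \emph{$(t,L)$-list-decodable} if every $y\in\Sigma^{n-t}$ lies in $D_t(x)$ for at most $L$ codewords $x$. Its \emph{rate} is $\frac1n\log_q|C|$.

The \emph{capacity of list-decoding} from a $\delta$ fraction of deletions is the supremum of the rates achieved by families of $(\lfloor\delta n\rfloor,L)$-list-decodable codes with $n\to\infty$ and $L$ polynomial in $n$.
\end{definition}

\begin{definition}
A \emph{weighting} for $t$ deletions is a function $v:\Sigma^{n-t}\to[0,\infty)$ such that $\sum_{y\in D_t(x)}v(y)\ge1$ for every $x\in\Sigma^n$.
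\end{definition}

If $v$ is a weighting and $C$ is $(t,L)$-list-decodable, then
\begin{equation}\label{eq:duality}
|C|\le\sum_{x\in C}\sum_{y\in D_t(x)}v(y)\le L\sum_{y\in\Sigma^{n-t}}v(y).
\end{equation}

\section{The Weight Inequality}\label{sec:weights}

In this section we show that the weights described in the introduction form a weighting.

\begin{theorem}[Weight Inequality]\label{thm:weights}
For every word $x$ over any alphabet and every $0\le t<|x|$,
\[
\sum_{y\in D_t(x)}\binom{t+r(y)-1}{t}^{-1}\ge1 .
\]
\end{theorem}

For example, if $x$ has $r$ runs that are all longer than $t$, then $D_t(x)$ consists of $\binom{t+r-1}{t}$ words with $r$ runs each, and equality holds.

\subsection{Counting Subsequences by Their Runs}

For a word $x$, define the polynomial
\[
G_x(z,w)=\sum_{y\preceq x}z^{|x|-|y|}\,w^{r(y)},
\]
where the sum is over distinct subsequences, including $\varnothing$. For a letter $b$, let $G^b_x$ be the part of this sum in which $y$ begins with $b$. Note that $G_x^b$ is divisible by $w$. Throughout this section we write
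\[
\sigma=1-z-w .
\]

Let $a$ be a letter. The subsequences of $ax$ that begin with $a$ are the words $ay$ with $y\preceq x$. The others are the subsequences of $x$ that do not begin with $a$. Therefore
\begin{equation}\label{eq:rec}
\begin{aligned}
G^a_{ax}&=G^a_x+w\,(G_x-G^a_x),\\
G^b_{ax}&=z\,G^b_x\qquad(b\ne a),\\
G_{ax}&=G_x-\sigma\,(G_x-G_x^a).
\end{aligned}
\end{equation}
Since $G_\varnothing=1$, the last line shows that there is a polynomial $K_x$ with
\begin{equation}\label{eq:K}
G_x=1-\sigma K_x .
\end{equation}
In particular $G_x(z,1-z)=1$, which is the total probability of the outputs of the adversary from the introduction.

We will call a polynomial \emph{non-negative} if all of its coefficients are non-negative.

\subsection{An Injection}

\begin{lemma}\label{lem:injection}
For every word $x$ and every two letters $a\neq b$, the polynomial
\[
\Delta_x^{b,a}=G_x-G_x^a+\frac{1-z}{w}\,G^b_x
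\]
is non-negative.
\end{lemma}

\begin{proof}
The polynomial has no term of degree greater than $|x|$ in $z$. For $0\le k\le|x|$ and $r\ge0$, the coefficient of $z^{|x|-k}w^r$ is $|Y_1|+|Y_2|-|Y_3|$, where:
\begin{itemize}
\item $Y_1$ consists of the $y\preceq x$ of length $k$ that have $r$ runs and do not begin with $a$.
\item $Y_2$ consists of the $y\preceq x$ of length $k$ that have $r+1$ runs and begin with $b$.
\item $Y_3$ consists of the $y\preceq x$ of length $k+1$ that have $r+1$ runs and begin with $b$.
\end{itemize}
We will construct an injection from $Y_3$ to $Y_1\cup Y_2$.

Write $y\in Y_3$ as $y=pp'$, where $p$ is the longest prefix of $y$ that uses only the letters $a$ and $b$. Then $p$ begins with $b$, and $p'$ is either empty or begins with a third letter. Let $\hat p$ be $p$ without its last letter, and map $y$ to $\hat y=\hat pp'$.

The word $\hat y$ is a subsequence of $x$ of length $k$, and it does not begin with $a$. It has $r(\hat p)+r(p')$ runs, which is either $r+1$ or $r$. In the first case $\hat p$ is non-empty and $\hat y\in Y_2$. In the second case $\hat y\in Y_1$.

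It remains to recover $y$ from $\hat y$. The word $\hat p$ is the longest prefix of $\hat y$ over $\{a,b\}$, so the position of the deleted letter is known. If $\hat y$ has $r+1$ runs, the deleted letter is the last letter of $\hat p$. Otherwise it is the other letter of $\{a,b\}$, or $b$ if $\hat p$ is empty.
\end{proof}

\subsection{A Differential Inequality}

Let $\DD$ be the derivation
\[
\DD=(1-z)\frac{\partial}{\partial z}-w\frac{\partial}{\partial w}.
\]
Thus $\DD z=1-z$, $\DD w=-w$ and $\DD\sigma=-\sigma$.

\begin{lemma}\label{lem:diff}
For every word $x$, the polynomial $K_x-\DD K_x$ is non-negative.
\end{lemma}

\begin{proof}
By Equation \eqref{eq:K}, we have $\DD G_x=\sigma(K_x-\DD K_x)$. So we must show that $\DD G_x$ is $\sigma$ times a non-negative polynomial. We will prove the same for
\[
H^b_x=G_x+\frac{\sigma}{w}\,G^b_x,
\]
for every letter $b$. This suffices: we may enlarge the alphabet and take a letter $b$ that does not occur in $x$, for which $H^b_x=G_x$.

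Substituting Equation \eqref{eq:rec}, we get for $b\ne a$
\begin{align*}
H^a_{ax}&=G_x-\sigma(G_x-G_x^a)+\frac\sigma wG^a_x+\sigma(G_x-G^a_x)=H^a_x,\\
H^b_{ax}&=(z+w)G_x+\sigma G^a_x+\frac{\sigma z}{w}G^b_x=zH^b_x+wH^a_x .
\end{align*}
Directly from the definitions, we also have
\[
(1-z)H^b_x-wH^a_x=\sigma G_x+\frac{\sigma(1-z)}{w}G^b_x-\sigma G^a_x=\sigma\Delta^{b,a}_x .
\]

We now use induction on the length of the word. For the empty word, $H^b_\varnothing=1$ and $\DD H^b_\varnothing=0$. Suppose that $\DD H^b_x=\sigma P^b_x$ with $P^b_x$ non-negative, for every $b$. Then $\DD H^a_{ax}=\sigma P^a_x$, and for $b\neq a$,
\begin{align*}
\DD H^b_{ax}&=z\,\DD H^b_x+w\,\DD H^a_x+(1-z)H^b_x-wH^a_x\\
&=\sigma\big(zP^b_x+wP^a_x+\Delta_x^{b,a}\big).
\end{align*}
The last factor is non-negative by Lemma \ref{lem:injection}.
\end{proof}

\subsection{Completing the Proof}

\begin{proof}[Proof of Theorem \ref{thm:weights}]
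The case $t=0$ is trivial, so let $1\le t<n=|x|$. Let $g(t,r)$ and $k(t,r)$ be the coefficients of $z^tw^r$ in $G_x$ and $K_x$. Thus $g(t,r)$ is the number of words in $D_t(x)$ with $r$ runs. Set
\[
e(t,r)=k(t,r)\Big/\binom{t+r}{t}.
\]
We need three facts about these numbers.

First, $G_x(z,0)=z^n$. By Equation \eqref{eq:K}, $K_x(z,0)=1+z+\dots+z^{n-1}$, so $e(t,0)=1$.

Second, $\DD(z^tw^r)=tz^{t-1}w^r-(t+r)z^tw^r$. The coefficient of $z^{t-1}w^r$ in $K_x-\DD K_x$ is therefore $(t+r)\,k(t-1,r)-t\,k(t,r)$. By Lemma \ref{lem:diff} it is non-negative, which is equivalent to
\begin{equation}\label{eq:monotone}
e(t-1,r)\ge e(t,r).
\end{equation}

Third, for $r\ge1$, Equation \eqref{eq:K} gives $g(t,r)=k(t,r-1)+k(t-1,r)-k(t,r)$. We divide by $\binom{t+r-1}{t}$ and use
\[
\binom{t+r-1}{t-1}=\frac tr\binom{t+r-1}{t},\qquad\binom{t+r}{t}=\Big(1+\frac tr\Big)\binom{t+r-1}{t},
\]
to obtain
\[
\frac{g(t,r)}{\binom{t+r-1}{t}}=\big(e(t,r-1)-e(t,r)\big)+\frac tr\big(e(t-1,r)-e(t,r)\big).
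\]

Now sum over $r\ge1$. Since $K_x$ is a polynomial, the first terms telescope to $e(t,0)=1$. The second terms are non-negative by Equation \eqref{eq:monotone}.
\end{proof}

\section{The List-Decoding Capacity}\label{sec:capacity}

\subsection{The Upper Bound}

\begin{proof}[Proof of Theorem \ref{thm:hamming}]
By Theorem \ref{thm:weights}, $v(y)=\binom{t+r(y)-1}{t}^{-1}$ is a weighting. Expanding the binomial coefficients shows that
\[
\binom{n-t-1}{j}\Big/\binom{t+j}{t}=\binom{n-1}{t+j}\Big/\binom{n-1}{t}.
\]
Grouping the words of length $n-t$ by their number of runs, we get
\begin{align*}
\sum_yv(y)&=\sum_{j=0}^{n-t-1}q(q-1)^j\,\frac{\binom{n-t-1}{j}}{\binom{t+j}{t}}\\
&=\frac{q}{\binom{n-1}{t}(q-1)^t}\sum_{i=t}^{n-1}\binom{n-1}{i}(q-1)^i\le\frac{q^n}{\binom{n-1}{t}(q-1)^t}.
\end{align*}
The first claim follows from Equation \eqref{eq:duality}.

For the second claim, let $\gamma=\frac{\delta}{(1-\delta)(q-1)}<1$. In the sum defining $V_q(n,t)$, each term is at most $\gamma$ times the next one. Also $\binom nt=\binom{n-1}{t}/(1-\delta)$. Hence
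\[
V_q(n,t)\le\frac{\binom{n-1}{t}(q-1)^t}{(1-\gamma)(1-\delta)}=\frac{\binom{n-1}{t}(q-1)^t}{1-\frac q{q-1}\delta}.\qedhere
\]
\end{proof}

\subsection{The Lower Bound}

The matching lower bound is the standard random coding argument, which we include for completeness.

\begin{proposition}\label{prop:random}
Let $V=V_q(n,t)$. If $L\ge n\log_2q$, then $M_q(n,t,L)\ge\lfloor q^n\min\{1,L/(8V)\}\rfloor$.
\end{proposition}

\begin{proof}
Put each word in the code independently with probability $\rho=\min\{1,L/(8V)\}$. By Theorem \ref{thm:super}, a given $y\in\Sigma^{n-t}$ is a subsequence of more than $L$ codewords with probability at most
\[
\binom{V}{L+1}\rho^{L+1}\le\Big(\frac e8\Big)^{L+1}<\frac12\,q^{-n}.
\]
So the code is $(t,L)$-list-decodable with probability greater than $\frac12$. Its size is binomial, and is therefore at least $\lfloor\rho q^n\rfloor$ with probability at least $\frac12$.
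\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:capacity}]
For $\delta<1-1/q$ we have $V_q(n,\lfloor\delta n\rfloor)=q^{(h_q(\delta)+o(1))n}$. Theorem \ref{thm:hamming} bounds the rate by $1-h_q(\delta)+o(1)$ whenever $L=q^{o(n)}$, and Proposition \ref{prop:random} attains this rate with $L=O(n)$.

A $(t,L)$-list-decodable code is also $(t',L)$-list-decodable for $t'\le t$, so the capacity does not increase with $\delta$. It tends to $0$ as $\delta\to1-1/q$, and so it vanishes from that point on.
\end{proof}

\section{Sharper Weights for a Single Deletion}\label{sec:single}

From now on the alphabet is $\{0,1\}$, and we write $D(x)=D_1(x)$. For $t=1$, the weights of Section \ref{sec:weights} are those of \cite{KK13}. We will replace them with integrals of the following functions.

\begin{theorem}\label{thm:flow}
Let $\theta=\frac\pi4(\sqrt2-1)=0.3253\ldots$ There are polynomials $F_x(s)$, one for each binary word $x$, with the following properties.
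\begin{enumerate}
\item $F_x(0)=1$ for every $x$, and $F_\varnothing(s)=1-s/2$.
\item $F_x'=-\sum_{y\in D(x)}F_y$ for every $x\neq\varnothing$.
\item $\sum_{x\in\{0,1\}^n}F_x(s)=\frac12(2-s)^{n+1}$ for every $n$.
\item $F_x(s)>0$ for every $x$ and every $0\le s\le\theta$.
\end{enumerate}
\end{theorem}

The first two properties already determine the $F_x$, but they do not explain the fourth. In this section we give an explicit formula and verify the first three properties. The fourth is proved in Section \ref{sec:analysis}.

\subsection{The Construction}

Define two linear operators on polynomials $\varphi(u,s)$:
\[
(A_0\varphi)(u,s)=\varphi(0,s)-\int_0^u\varphi(\xi,s)\,d\xi,\qquad
(A_1\varphi)(u,s)=\varphi(s,s)-\int_u^s\varphi(\xi,s)\,d\xi .
\]
Let $\varphi_\varnothing=1$, and let $\varphi_{xa}=A_a\varphi_x$ for $a\in\{0,1\}$. Then
\begin{equation}\label{eq:du}
\partial_u\varphi_{x0}=-\varphi_x,\qquad\partial_u\varphi_{x1}=\varphi_x .
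\end{equation}
Hence $\varphi_{x0}+\varphi_{x1}$ does not depend on $u$, and we may define
\[
F_x(s)=\tfrac12\big(\varphi_{x0}+\varphi_{x1}\big).
\]

We have $\varphi_x(0,0)=1$ for every $x$, and $\varphi_0+\varphi_1=2-s$. This is the first property. If $\varphi$ does not depend on $u$, then $(A_0+A_1)\varphi=(2-s)\varphi$. So the sum of $\varphi_x$ over all words of length $n+1$ is $(2-s)^{n+1}$, which is the third property.

\subsection{The Deletion Equation}

Let $\psi_x=\sum_{y\in D(x)}\varphi_y$. If $x$ ends with the letter $a$, then $D(xa)=D(x)a$. Otherwise $D(xa)$ is the disjoint union of $D(x)a$ and $\{x\}$. Therefore
\begin{equation}\label{eq:psi}
\psi_{xa}=\begin{cases}A_a\psi_x&\text{if $x$ ends with $a$,}\\ A_a\psi_x+\varphi_x&\text{otherwise.}\end{cases}
\end{equation}

\begin{lemma}\label{lem:ds}
For every word $x$,
\[
\text{\rm(i)}\quad\partial_s\varphi_{x0}=\varphi_x-\psi_{x0},\qquad\qquad\text{\rm(ii)}\quad\partial_s\varphi_{x1}=-\psi_{x1}.
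\]
\end{lemma}

\begin{proof}
Let $\bar x$ be the complement of $x$. The substitution $u\mapsto s-u$ exchanges $A_0$ and $A_1$, so $\varphi_{\bar x}(u,s)=\varphi_x(s-u,s)$. Under this substitution, (i) for $\bar x$ becomes
\[
(\partial_s+\partial_u)\varphi_{x1}=\varphi_x-\psi_{x1}.
\]
By Equation \eqref{eq:du}, this is (ii) for $x$. It therefore suffices to prove (i) for each word, assuming both claims for all shorter words.

For $x=\varnothing$, we have $\varphi_0=1-u$ and $\psi_0=1$, so (i) holds. For other words we use the fact that $A_0$ commutes with $\partial_s$, together with Equation \eqref{eq:psi}.
\begin{itemize}
\item If $x=x'1$, then $\partial_s\varphi_{x0}=A_0\,\partial_s\varphi_x=-A_0\psi_x=\varphi_x-\psi_{x0}$.
\item If $x=x'0$, then $\partial_s\varphi_{x0}=A_0(\varphi_{x'}-\psi_x)=\varphi_x-\psi_{x0}$.\qedhere
\end{itemize}
\end{proof}

A non-empty word $x$ ends with exactly one of the two letters. By Lemma \ref{lem:ds} and Equation \eqref{eq:psi},
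\[
2F_x'=\varphi_x-\psi_{x0}-\psi_{x1}=-(A_0+A_1)\psi_x=-2\sum_{y\in D(x)}F_y .
\]
This is the second property.

\section{Analysis of the Weights}\label{sec:analysis}

\subsection{Positivity}

Applying $A_0$ to a positive function gives a positive function unless the integral of the function is as large as its value at the left endpoint. We will rule this out by finding a family of functions that is preserved by both operators.

Let $\kappa=\cot(\pi/8)=1+\sqrt2$, so that $\kappa\theta=\pi/4$. For $0\le u\le\theta$, let
\[
f(u)=\frac{\sin(\kappa u+\pi/8)}{\sin(\pi/8)} .
\]
This function increases from $f(0)=1$ to $f(\theta)=\kappa$, and it satisfies $f'(u)=\kappa f(\theta-u)$. Integrating, we get
\begin{equation}\label{eq:f}
f(u)=1+\kappa\int_{\theta-u}^\theta f,\qquad\text{and in particular}\qquad1-\int_0^\theta f=\frac1\kappa .
\end{equation}

Fix $0\le s\le\theta$, and regard $A_0$ and $A_1$ as operators on continuous functions of $u\in[0,s]$.

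\begin{definition}
A continuous function $\varphi$ on $[0,s]$ is \emph{balanced} if it is positive and, for every $u\in[0,s]$,
\[
\varphi(u)\le\varphi(0)\,f(u)\qquad\text{and}\qquad\varphi(u)\le\varphi(s)\,f(s-u).
\]
\end{definition}

\begin{lemma}\label{lem:balanced}
If $\varphi$ is balanced, then so are $A_0\varphi$ and $A_1\varphi$.
\end{lemma}

\begin{proof}
The definition is symmetric under $u\mapsto s-u$, so it suffices to consider $\chi=A_0\varphi$. This function is decreasing, and by Equation \eqref{eq:f},
\[
\chi(s)=\varphi(0)-\int_0^s\varphi\ \ge\ \varphi(0)\Big(1-\int_0^\theta f\Big)=\frac{\varphi(0)}{\kappa}>0 .
\]
Hence $\chi$ is positive, and $\chi(u)\le\chi(0)\le\chi(0)f(u)$.

For the other inequality, we use $\varphi(0)\le\kappa\chi(s)$, and then the fact that $f$ is increasing:
\begin{align*}
\chi(u)=\chi(s)+\int_u^s\varphi&\le\chi(s)\Big(1+\kappa\int_u^sf\Big)\\
&\le\chi(s)\Big(1+\kappa\int_{\theta-(s-u)}^\theta f\Big)=\chi(s)\,f(s-u).\qedhere
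\end{align*}
\end{proof}

The constant function $1$ is balanced, so every $\varphi_x(\cdot,s)$ is balanced and $F_x(s)>0$. This concludes the proof of Theorem \ref{thm:flow}.

\subsection{Combining the Terms}

Fix $n\ge1$. For $y\in\{0,1\}^{n-1}$, let
\[
v(y)=\int_0^\theta F_y(s)\,ds>0,\qquad\text{and let}\qquad E=\sum_{x\in\{0,1\}^n}F_x(\theta).
\]
By Theorem \ref{thm:flow}, $E=\frac12(2-\theta)^{n+1}<1.675^n$, and every $x\in\{0,1\}^n$ satisfies
\begin{equation}\label{eq:exact}
1=\sum_{y\in D(x)}v(y)+F_x(\theta).
\end{equation}

For a set $C\subseteq\{0,1\}^n$, let $\mu_C(y)$ be the number of $x\in C$ with $y\in D(x)$. Summing Equation \eqref{eq:exact} over $C$ gives
\begin{equation}\label{eq:master}
|C|=\sum_y\mu_C(y)\,v(y)+\sum_{x\in C}F_x(\theta),
\end{equation}
where the last sum lies between $0$ and $E$. When $C$ is the set of all words, $\mu_C(y)=n+1$ by Theorem \ref{thm:super}. Therefore
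\begin{equation}\label{eq:total}
\sum_yv(y)=\frac{2^n-E}{n+1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:vt}]
If $C$ is $(1,L)$-list-decodable, then $\mu_C\le L$. Equations \eqref{eq:master} and \eqref{eq:total} give $|C|\le L2^n/(n+1)+E$.

For the lower bound, the $n+1$ codes $\VT_a(n)$ partition $\{0,1\}^n$, and each of them corrects one deletion \cite{Lev66}. The union of the $L$ largest is $(1,L)$-list-decodable and has at least $L2^n/(n+1)$ words. The last claim follows because $|\VT_0(n)|\ge2^n/(n+1)$ and $1.675<2^{3/4}$.
\end{proof}

\subsection{Optimal Codes are Almost Perfect}

The same identity restricts the form of any counterexample to the conjecture. A \emph{hole} of a code $C$ is a word $y$ with $\mu_C(y)=0$, and a code without holes is \emph{perfect}. All the codes $\VT_a(n)$ are perfect.

\begin{corollary}\label{cor:holes}
Let $n\ge2$. A single-deletion-correcting code with at least $2^n/(n+1)$ codewords has at most $3n\cdot1.675^n$ holes.
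\end{corollary}

\begin{proof}
By Equations \eqref{eq:master} and \eqref{eq:total}, the holes have total weight at most $E$. By Theorem \ref{thm:flow}, every $F_x$ is decreasing on $[0,\theta]$, and hence is at most $1$ there. For $y$ of length $n-1$ it follows that $F_y'\ge-n$, so
\[
v(y)\ge\int_0^{1/(2n)}(1-ns)\,ds=\frac3{8n}.\qedhere
\]
\end{proof}

\section{Discussion}\label{sec:discussion}

We showed that deletion codes obey the Hamming bound. This determines the capacity of list-decoding from deletions, and it determines the size of the best binary single-deletion code up to an exponentially small relative error.

However, the exact optimality of $\VT_0(n)$ remains open, and better weights will not settle it. We prove the following in Appendix \ref{app:limit}.

\begin{proposition}\label{prop:limit}
For $n\ge7$, every weighting for one binary deletion has total weight at least $(2^n+2^{n/3-2})/(n+1)$.
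\end{proposition}

On the other hand, it is known \cite{Slo02} that
\[
|\VT_0(n)|=\frac1{2(n+1)}\sum_{\substack{d\mid n+1\\ d\text{ odd}}}\phi(d)\,2^{(n+1)/d},
\]
where $\phi$ is Euler's function. When $3$ does not divide $n+1$, this is at most $2^n/(n+1)+2^{(n+1)/5}$. For large $n$ of this kind, every weighting therefore exceeds $|\VT_0(n)|$ by an exponential amount. In view of Corollary \ref{cor:holes}, a natural next step is to decide whether there are almost perfect codes that are far from every $\VT_a(n)$.

Furthermore, for unique decoding with $t\ge2$ there is still a large gap between Theorem \ref{thm:hamming} and the known codes. For fixed $t$, our bound requires $t\log_2n-O_t(1)$ redundant bits, while the codes of \cite{EG26} use about $(2t-1)\log_2n$.

Finally, our results do not determine the capacity of the $\text{BDC}_p$, and the codes that achieve the capacity in Corollary \ref{cor:capacity} are random. For random deletions, \cite{Rub21} makes any code efficient with almost no loss in rate. It would be very interesting to achieve the rate $1-h_q(\delta)$ against an adversary with an efficient list-decoder, and to find the capacity when insertions and deletions occur together.

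\section{Appendix}
\subsection{Proof of Proposition \ref{prop:limit}}\label{app:limit}

For a binary word $y$, let $I(y)=\{x:y\in D(x)\}$. Each word of $I(y)$ is obtained in exactly one way, either by inserting $\bar y_i$ just before some $y_i$, or by appending a letter to $y$. We will call a function $g:\{0,1\}^\ell\to[-1,1]$ \emph{null} if $\sum_{x\in I(y)}g(x)=0$ for every $y\in\{0,1\}^{\ell-1}$.

Let $g_\ell(x)=(-1)^j/\binom\ell j$, where $j$ is the number of ones in $x$. If $y$ has $j$ ones, then $I(y)$ contains $j+1$ words with $j$ ones and $\ell-j$ words with $j+1$ ones. Since $(j+1)/\binom\ell j=(\ell-j)/\binom\ell{j+1}$, the function $g_\ell$ is null. For even $\ell$, its values sum to $1$.

Given null functions $g$ and $g'$ on words of lengths $\ell,\ell'\ge1$, define a function on words of length $\ell+\ell'+1$ by
\[
(g*g')(x\,a\,x')=g(x)\,g'(x'),\qquad a\in\{0,1\}.
\]
The sum of its values is twice the product of the sums of $g$ and $g'$.

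We claim that $g*g'$ is null. Let $y$ have length $\ell+\ell'$, and split $I(y)$ into two parts.
\begin{itemize}
\item The insertions before $y_1,\dots,y_{\ell+1}$ all have the same last $\ell'$ letters. Their first $\ell$ letters run once through $I(y_1\cdots y_{\ell-1})$.
\item The remaining words all have the same first $\ell$ letters. Their last $\ell'$ letters run once through $I(y_{\ell+2}\cdots y_{\ell+\ell'})$.
\end{itemize}
The sum of $g*g'$ over each part vanishes, which proves the claim.

Since $n\ge7$, we can write $n+1=3\alpha+5\beta$ with integers $\alpha\ge0$ and $0\le\beta\le2$. The product $g$ of $\alpha$ copies of $g_2$ and $\beta$ copies of $g_4$ is a null function on $\{0,1\}^n$. Its values sum to $2^{\alpha+\beta-1}\ge2^{n/3-2}$.

The function $\lambda=(1+g)/(n+1)$ is non-negative and sums to $1$ over every $I(y)$. Therefore every weighting $v$ satisfies
\[
\sum_yv(y)=\sum_x\lambda(x)\sum_{y\in D(x)}v(y)\ge\sum_x\lambda(x)\ge\frac{2^n+2^{n/3-2}}{n+1}.
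\]

\end{document}
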